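\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\FF}{\mathcal{F}_n}

\begin{document}

\begin{center}
\large\bfseries Uniform hyperbolicity of the free factor graphs
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The free factor graph of a free group of rank $n\geq 3$
records the inclusions between its free factors, up to conjugacy.
Bestvina and Feighn proved that it is hyperbolic, with a constant
depending on $n$. We prove that one constant works for all $n$.
Moreover, Stallings folding sequences follow geodesics of this graph
with an error independent of $n$. The argument does not use
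hyperbolicity in fixed rank, of which it gives a short new proof.
\end{abstract}

\section{Introduction}

We study the following graph $\FF$, associated with a free group $F$
of rank $n\geq 3$. Its vertices are the conjugacy classes of
non-trivial proper free factors of $F$. Two distinct vertices are
adjacent if they have representatives one of which contains the
other. The graph $\FF$ is called the \emph{free factor graph}. It is
connected, and we give all its edges length $1$. It serves the group
$\mathrm{Out}(F)$ in the way in which the curve graph serves the
mapping class group of a surface. A graph is
\emph{$\delta$--hyperbolic} if for every geodesic triangle there is a
point within distance $\delta$ of all three sides.

Masur--Minsky \cite{MM} proved that curve graphs are hyperbolic.
Later Aougab \cite{A}, Bowditch \cite{B}, Clay--Rafi--Schleimer
\cite{CRS} and Hensel--Przytycki--Webb \cite{HPW} showed
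independently that they are \emph{uniformly} hyperbolic: the constant
$\delta$ does not depend on the surface. This raises the question
whether the same holds for free groups.

Hyperbolicity of $\FF$ is due to Bestvina--Feighn \cite{BF}.
Handel--Mosher \cite{HM} proved hyperbolicity of the free splitting
graph, and Kapovich--Rafi \cite{KR} deduced from it a second proof for
$\FF$. Hilion--Horbez \cite{HH} obtained both theorems by surgery on
spheres. In all these articles the constants depend on $n$. The
closest rank-independent result known to us is that of
Clay--Qing--Rafi \cite{CQR}: two surgery paths with the same endpoints
in the free splitting graph are at Hausdorff distance at most $4$.
This controls certain bigons, but not triangles. To our knowledge,
uniform hyperbolicity of the graphs $\FF$ has remained open. We
establish it here.

\begin{theorem}
\label{thm:main}
There is a constant $\delta$ such that $\FF$ is $\delta$--hyperbolic
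for every $n\geq 3$.
\end{theorem}

The proof also locates the geodesics. A graph with fundamental group
$F$ has a \emph{shadow} in $\FF$, formed by the free factors
represented by its subgraphs. Shadows and folding sequences are
defined in Section~\ref{sec:folding}.

\begin{theorem}
\label{thm:geodesics}
There is a constant $D$, independent of $n$, with the following
property. Consider a folding sequence from $G$ to $R$, and a geodesic
of $\FF$ from a vertex in the shadow of $G$ to a vertex in the shadow
of $R$. Then the union of the shadows of all the terms of the sequence
is at Hausdorff distance at most $D$ from this geodesic.
\end{theorem}

For versions with $D$ depending on $n$, see \cite{BF,KR}.

\medskip

\textbf{Outline of the idea.} Our scheme has a parallel in the work of
Przytycki--Schultens \cite{PS} on the Kakimizu complex. They move each
vertex towards a fixed basepoint by a cut-and-paste \emph{projection}.
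They check that the projection is well-defined
\cite[Proposition 4.4]{PS}, and that with respect to a suitable order
each vertex is \emph{dominated} by its projection
\cite[Lemma 6.1]{PS}. This yields contractibility. For arcs on
surfaces, surgery of a similar kind was used in \cite{HOP,HPW}.

We take as the basepoint a graph $R$ with fundamental group $F$. A
free factor $A$ is represented by a subgraph of a graph that folds
onto $R$. (In terms of dual spheres, a fold undoes a cut-and-paste
operation.) We order the intermediate graphs by their number $V$ of
edges, and their shadows are the projections $\pi_V(A)$. We say that
two free factors \emph{agree at volume $V$} if the two graphs with $V$
edges carry a common cyclically reduced loop of $R$.

We prove two statements. First, if $A$ and $B$ agree at volume $V$,
then $\pi_V(A)$ and $\pi_V(B)$ are close. In particular, the
projection is coarsely well-defined. Second, any two loops carried by
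one graph are dominated by a single loop, once we have moved a bounded
distance towards $R$. This makes agreement coarsely transitive. Hence
the projection paths merge as they would in a tree, which forces
hyperbolicity.

Each of our counting arguments loses a factor polynomial in $n$. This
does no harm, since the distance in $\FF$ is bounded by a multiple of
the logarithm \emph{to base $n$} of the ratio of volumes, plus a
constant.

\medskip

\textbf{Remaining questions.} We do not know if the free splitting
graphs are uniformly hyperbolic. Our estimates start from the fact
that two graphs have close shadows if some loop misses an edge in each
of them. This has no counterpart in the free splitting graph.

\medskip

\textbf{Organisation of the article.} Section~\ref{sec:folding}
introduces shadows and folding sequences, and
Section~\ref{sec:estimates} contains the logarithmic distance
estimates. We construct dominating loops in
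Section~\ref{sec:domination} and compare projections in
Section~\ref{sec:projection}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:hyperbolicity} and Theorem~\ref{thm:geodesics} in
Section~\ref{sec:geodesics}.

\medskip

\textbf{Attributions.} The strategy of absorbing polynomial losses
into such a logarithm was used for curve graphs by Aougab \cite{A}.
Shadows, the estimates of Section~\ref{sec:estimates} with linear
instead of logarithmic bounds, and the use of long segments that
survive folding go back to \cite{BF}. Lemma~\ref{lem:middle} is a form
of bounded cancellation \cite{C,BFH}. The auxiliary graphs in the
proof of Lemma~\ref{lem:circuit} are Whitehead graphs \cite{W}. We
include the proofs of all these lemmas, since we need to follow the
dependence on $n$.

\section{Shadows and folding sequences}
\label{sec:folding}

In this section we describe how graphs determine vertices of $\FF$.
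For non-empty sets $X,Y$ of vertices of $\FF$, we denote by $d(X,Y)$
the diameter of $X\cup Y$. This function satisfies the triangle
inequality.

A \emph{marked graph} is a finite connected graph $G$ with all
vertices of valence at least $2$, together with an identification of
$\pi_1(G)$ with $F$, up to conjugation. Its \emph{volume} $|G|$ is the
number of its edges, so that $|G|\geq n\geq 3$. The vertices of
valence at least $3$ are called \emph{nodes}. They cut $G$ into arcs
called \emph{branches}. There are at most $2n-2$ nodes and at most
$3n-3$ branches.

All paths in marked graphs are edge paths, and $|w|$ is the length of
a path $w$. A path is \emph{reduced} if it does not backtrack. A
\emph{loop} is a non-trivial cyclically reduced closed path,
considered up to a cyclic shift. A \emph{circuit} is an embedded loop.
Loops in $G$ correspond bijectively to non-trivial conjugacy classes
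in $F$, and we use the same letter for both. A class $g$ \emph{misses}
an edge of $G$ if its loop in $G$ does not cross that edge. For this
it suffices that some closed path representing $g$ avoids the edge.

A non-trivial class $g$ is \emph{simple} if it has a representative in
a proper free factor. Since intersections of free factors are free
factors, there is then a smallest such factor. It defines a vertex
$[g]$ of $\FF$.

\begin{defin}
Since a marked graph $G$ has no vertices of valence $1$, each of its
connected proper subgraphs has rank less than $n$. The \emph{shadow}
of $G$ is the set of vertices of $\FF$ represented by those subgraphs
that are not trees. Inside the symbol $d$, a marked graph stands for
its shadow.
\end{defin}

\begin{lemma}
\label{lem:shadow}
The shadow of $G$ has diameter at most $4$. If $g$ misses an edge of
$G$, then $g$ is simple and $d([g],G)\leq 5$. If $g$ also misses an
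edge of $G'$, then $d(G,G')\leq 10$.
\end{lemma}

\begin{proof}
Let $K$ be a connected proper subgraph. Extend a maximal tree of $K$
to a maximal tree of $G$, and choose an edge $e$ lying neither in the
latter tree nor in $K$. Then $K$ is contained in the connected graph
$G\setminus e$. Let $e'$ be chosen in this way for another subgraph
$K'$. Since $n\geq 3$, some circuit $c$ avoids both $e$ and $e'$. The
inclusions
$$K\subset G\setminus e\supset c\subset G\setminus e'\supset K'$$
prove the first assertion. If $g$ misses an edge, then $[g]$ is equal
or adjacent to the vertex represented by the image of its loop. This
gives the other two assertions.
\end{proof}

Let $R$ be a marked graph. A \emph{morphism} $G\to R$ is a map sending
vertices to vertices and edges to edges, which respects the markings
and satisfies the following condition, where the \emph{label} of an
oriented edge or path in $G$ is its image in $R$.
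\begin{equation}
\label{eq:taut}
\text{Each vertex of $G$ has two outgoing edges with different labels.}
\end{equation}
In particular, the label of each branch is reduced.

We recall how to factor a morphism, following Stallings \cite{S}.
Suppose that two distinct oriented edges have the same initial vertex
and the same label. Their terminal vertices differ, since the morphism
is $\pi_1$--injective. Identifying the two edges is therefore a
homotopy equivalence, called a \emph{fold}. A fold decreases the
volume by one. It preserves condition~(\ref{eq:taut}), so it produces
again a marked graph with a morphism to $R$. If no fold is possible,
then the morphism is a $\pi_1$--surjective immersion, hence an
isomorphism.

\begin{defin}
A \emph{folding sequence over $R$} is a factorisation of a morphism
into folds
$$G=G_t\to G_{t-1}\to\ldots\to G_{|R|}=R,$$
indexed so that $|G_V|=V$. We call $G_t$ the \emph{top} term. A term
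$G_V$ \emph{carries} a loop $h$ of $R$ if $h$ is the label of a closed
path in $G_V$. That path is then the loop representing $h$ in $G_V$.
\end{defin}

We will use the following two observations without comment. If $G_V$
carries $h$, then so does every $G_U$ with $U\leq V$. If moreover $h$
misses an edge of $G_U$, then it misses an edge of $G_V$, since folds
are surjective.

A folding sequence is \emph{adapted} to a vertex $A$ of $\FF$ if its
top term has a subgraph that represents $A$ and is immersed in $R$.
In that case every term carries every loop representing an element
of $A$.

\begin{lemma}
\label{lem:adapted}
For every $R$ and $A$ there is a folding sequence over $R$ adapted
to $A$.
\end{lemma}

\begin{proof}
Let $K\to R$ be the core of the cover of $R$ corresponding to $A$.
Choose a vertex $v$ of $K$, with image $v'$. Then $\pi_1(K,v)$ is a
free factor of $\pi_1(R,v')$. Represent a basis of a complementary
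factor by reduced closed paths based at $v'$, and attach to $K$ at $v$
subdivided circles with these labels. The map from the resulting graph
to $R$ is a $\pi_1$--isomorphism satisfying~(\ref{eq:taut}). We factor
it into folds.
\end{proof}

\section{Distance estimates}
\label{sec:estimates}

In this section we show that quantities polynomial in $n$ correspond
to distances independent of $n$. Below, $k$ is a positive integer.

\begin{lemma}
\label{lem:preimages}
Let $G_U,G_V$ be terms of a folding sequence, with $U\leq V$. If some
edge of $G_U$ has fewer than $n^k$ preimages in $G_V$, then
$$d(G_U,G_V)\leq 20k.$$
In particular, this holds if $V<n^kU$. Moreover, consecutive terms
satisfy $d(G_U,G_{U+1})\leq 10$.
\end{lemma}

\begin{proof}
Suppose first $k=1$. After removing fewer than $n$ edges from $G_V$,
we are left with a graph containing a circuit. Hence some class misses
an edge in both $G_V$ and $G_U$, and Lemma~\ref{lem:shadow} gives
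$d(G_U,G_V)\leq 10$. This applies to consecutive terms, since under a
fold each edge has at most $2<n$ preimages.

For $k\geq 2$ we argue by induction. Let $W\in[U,V]$ be largest such
that every edge of $G_W$ has at least $n$ preimages in $G_V$. If there
is no such $W$, then the first case applies. Otherwise $W<V$, and the
first case gives
$$d(G_W,G_V)\leq d(G_W,G_{W+1})+d(G_{W+1},G_V)\leq 20.$$
The given edge of $G_U$ has fewer than $n^{k-1}$ preimages in $G_W$,
so $d(G_U,G_W)\leq 20(k-1)$, as required. Finally, the average number
of preimages in $G_V$ of an edge of $G_U$ is $V/U$.
\end{proof}

\begin{lemma}
\label{lem:crossings}
If a simple class $g$ crosses some edge of a marked graph $G$ fewer
than $n^k$ times, then $d([g],G)\leq 20k+15$. In particular, if it
crosses some edge at most twice, then $d([g],G)\leq 35$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shadow} we can assume that $g$ crosses every edge of
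$G$. Take a folding sequence over $G$ adapted to $[g]$. All its terms
carry $g$, and $g$ misses an edge of the top term. Let $V$ be largest
such that $g$ crosses every edge of $G_V$. Each preimage in $G_V$ of
the given edge accounts for at least one crossing, so there are fewer
than $n^k$ of them. By Lemmas~\ref{lem:shadow}
and~\ref{lem:preimages} we have
$$d([g],G)\leq d([g],G_{V+1})+d(G_{V+1},G_V)+d(G_V,G)
\leq 5+10+20k.$$
\end{proof}

\section{Domination}
\label{sec:domination}

From now on we fix a marked graph $R$, and all folding sequences are
over $R$. In this section we find loops that are carried by a graph
whenever a given loop is.

\begin{defin}
Let $h,r$ be loops of $R$. We say that $r$ \emph{dominates $h$ at
volume $U$} if the following holds for every term $G$ of every folding
sequence, provided $|G|\leq U$. If $G$ carries $h$, then $G$ carries
$r$, and every edge of $G$ crossed by $r$ is crossed by $h$.
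\end{defin}

Dominating loops exist because a long label determines the middle of a
path.

\begin{lemma}
\label{lem:middle}
Two paths in a term $G_V$ that have the same reduced label of length
$2V$ have the same middle vertex.
\end{lemma}

\begin{proof}
Consider first a single fold, identifying edges $e_1,e_2$ with a
common initial vertex. Suppose that two paths have the same reduced
image under this fold. If their $i$--th edges differ, then these are
$e_1,e_2$ or their reverses $\bar e_1,\bar e_2$. In the first case the
next edges, if they exist, start at different vertices, so they have
to be $\bar e_1,\bar e_2$. Then the image would not be reduced. Hence
the $i$--th edges are the last ones. Symmetrically, in the second case
they are the first ones.

By induction, two paths in $G_V$ with the same reduced label coincide
outside their first $V-|R|$ and last $V-|R|$ edges. Since $V-|R|<V$,
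the lemma follows.
\end{proof}

We denote by $h^\infty$ the bi-infinite periodic path running around a
loop $h$.

\begin{cor}
\label{cor:repeat}
Suppose that $h^\infty$ or its reverse contains a subpath $wuw$ with
$|w|\geq 2U>0$, where $u$ may be trivial. Then $r=wu$ is a loop
dominating $h$ at volume $U$.
\end{cor}

\begin{proof}
Since $wuw$ is a reduced path, $wu$ is closed and cyclically reduced.
If $G$ carries $h$, then $wuw$ labels a path in $G$ using only edges
crossed by $h$. Suppose $|G|\leq U$. By Lemma~\ref{lem:middle}, the
two subpaths labelled by $w$ arrive at the same vertex after $|G|$
steps. The part of the path between these two moments is closed, and
its label is a cyclic shift of $wu$.
\end{proof}

The first application replaces a loop by one to which
Lemma~\ref{lem:crossings} can be applied, if it is simple.

\begin{lemma}
\label{lem:return}
Suppose that a term $G$ carries $h$ and that $|G|\geq 6nU>0$. Then $G$
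carries a loop $r$ that dominates $h$ at volume $U$ and crosses some
edge of $G$ at most twice.
\end{lemma}

\begin{proof}
If $h$ misses an edge of $G$, we take $r=h$. Otherwise, $h$ traverses
a longest branch $b$ of $G$, which satisfies
$|b|\geq |G|/(3n)\geq 2U$. Among the pairs of distinct traversals of
$b$ by $h^\infty$ in the same direction, choose a closest one. After
orienting $b$ accordingly, we obtain a subpath $bub$. By minimality,
$u$ does not traverse $b$ in this direction, and traverses it at most
once in the opposite direction. Let $r$ be the label of $bu$. It
dominates $h$ at volume $U$ by Corollary~\ref{cor:repeat}.
\end{proof}

The second application resembles \cite[Lemma 6.1]{PS}. It
will be responsible for the slimness of triangles.

\begin{prop}
\label{prop:domination}
Suppose that a term $G_V$ of a folding sequence carries loops $h$ and
$h'$. Then there is an index $U\leq V$ such that
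\begin{enumerate}[(i)]
\item
we have $d(G_W,G_V)\leq 170$ for all $U\leq W\leq V$,
\item
$U=|R|$ or there is a loop dominating both $h$ and $h'$ at volume $U$.
\end{enumerate}
\end{prop}

\begin{proof}
We descend along the sequence in three stages.

Let $V_1\leq V$ be largest such that each of $h,h'$ crosses every edge
of $G_{V_1}$. For $V_1<W\leq V$, one of $h,h'$ misses an edge of
$G_W$, and hence also of $G_V$. By Lemma~\ref{lem:shadow} we then have
$d(G_W,G_V)\leq 10$. If $V_1$ does not exist, this applies to all
$W\leq V$ and we take $U=|R|$. Otherwise we obtain
$$d(G_W,G_V)\leq 20\quad\text{for } V_1\leq W\leq V.$$

Next, let $V_2\leq V_1$ be largest such that every edge of $G_{V_2}$
has at least $n^3$ preimages in $G_{V_1}$. For $V_2<W\leq V_1$,
Lemma~\ref{lem:preimages} gives $d(G_W,G_{V_1})\leq 60$. Again, if
$V_2$ does not exist, we take $U=|R|$. Otherwise we obtain
$$d(G_W,G_{V_1})\leq 70\quad\text{for } V_2\leq W\leq V_1.$$

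Now cut $G_{V_2}$ at its nodes and at the images of the nodes of
$G_{V_1}$. This produces fewer than $5n$ arcs. Let $s$ be a longest
one, with some orientation, and let $w$ be its label. Then
$V_2\leq 5n|w|$.

A vertex of $G_{V_1}$ mapping to an interior vertex of $s$ has valence
$2$. By~(\ref{eq:taut}), its two edges map to the two edges of $s$ at
that interior vertex. Hence each preimage of an edge of $s$ extends to
a unique lift of $s$, and this lift lies in a branch of $G_{V_1}$. In
this way we obtain at least $n^3$ lifts of $s$, no two of which share
an edge. Since $n^3>2(3n-3)$, two of them lie in the same branch and
have the same direction. The label of that branch, suitably oriented,
contains a subpath $wuw$.

Both $h$ and $h'$ traverse this branch, by the choice of $V_1$. Put
$$U=\max\{|R|,\lfloor |w|/2\rfloor\}\leq V_2.$$
If $U>|R|$, then by Corollary~\ref{cor:repeat} the loop $wu$ dominates
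both $h$ and $h'$ at volume $U$. This proves (ii). Furthermore, we
have $|w|\leq 2U+1\leq 3U$, and so $V_2\leq 15nU<n^4U$. By
Lemma~\ref{lem:preimages},
$$d(G_W,G_{V_2})\leq 80\quad\text{for } U\leq W\leq V_2.$$
Adding the three estimates gives (i).
\end{proof}

\section{Projection map}
\label{sec:projection}

In this section we define the projection towards $R$ and show that,
up to a bounded error, it is determined by any one of the loops that
it carries.

\begin{defin}
\label{def:projection}
For each vertex $A$ of $\FF$ we choose a folding sequence $(G^A_V)$
adapted to $A$. Let $t(A)$ be the volume of its top term. For
$|R|\leq V\leq t(A)$, the \emph{projection} $\pi_V(A)$ is the shadow
of $G^A_V$. Note that $A\in\pi_{t(A)}(A)$.
\end{defin}

The following implies in particular that two choices of the sequence
give close projections, as long as both are defined.

\begin{prop}
\label{prop:well-defined}
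Let $G_V$ and $G'_V$ be terms of the same volume in two folding
sequences. If they carry a common loop, then $d(G_V,G'_V)\leq 370$.
\end{prop}

Before giving the proof, we explain how a common loop allows us to
transfer a circuit from one graph to another.

\begin{lemma}
\label{lem:circuit}
Let $G,G'$ be terms of folding sequences carrying a common loop $r$,
and put $W=|G'|$. Let $c$ be a shortest circuit of $G$, and suppose
that its length $\sigma$ is at least $6nW$. Then one of the following
holds.
\begin{enumerate}[(i)]
\item
The class $r$ is simple and $d([r],G)\leq 15$.
\item
The loop representing $c$ in $G'$ has length at most
$\sigma+108n^3W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a branch of $G$ \emph{long} if it has at least $2W$ edges. The
remaining branches have total length at most $(3n-3)2W<\sigma$. Hence
together with the nodes they form a forest, whose components we call
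\emph{clusters}. By Lemma~\ref{lem:shadow} we can assume that $r$
traverses every branch, since otherwise (i) holds.

For a cluster $K$, consider the following auxiliary graph. Its
vertices are the ends of long branches attached to $K$. Two ends are
joined if $r^\infty$ at some moment enters $K$ through one of them and
next leaves $K$ through the other.

Suppose first that for some $K$ the auxiliary graph is disconnected.
Partition the ends at $K$ into two non-empty sets with no auxiliary
edge between them. Collapse each cluster to a vertex. Then replace the
vertex coming from $K$ by a new edge, attaching the two sets of ends
to its two endpoints. We obtain a marked graph $\widehat G$ in which
$r$ misses the new edge. A circuit of $G$ avoiding a chosen long
branch misses an edge in both $G$ and $\widehat G$. By
Lemma~\ref{lem:shadow}, the class $r$ is simple and
$$d([r],G)\leq d([r],\widehat G)+d(\widehat G,G)\leq 15.$$

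Suppose now that all the auxiliary graphs are connected. For an end
$p$ of a long branch, let $v_p$ be the vertex of that branch lying $W$
edges away from $p$. Run along $r^\infty$ simultaneously in $G$ and in
$G'$, reading the same labels. Each passage through $v_p$ is the
middle of a subpath of length $2W$ of the branch, and up to reversal
this subpath is always the same. By Lemma~\ref{lem:middle}, at all
these moments we are at the same vertex of $G'$. Denote it by $v'_p$.

For ends $p,q$ at a cluster $K$, let $\gamma_{pq}$ be the path that
runs from $v_p$ through $p$ into the tree $K$, crosses $K$ without
backtracking, and continues through $q$ to $v_q$. Its length is at
most $2W+(3n-3)2W\leq 6nW$. If $p,q$ are joined in the auxiliary
graph, then $\gamma_{pq}$ or its reverse is a subpath of $r^\infty$.
Hence there is a path in $G'$ from $v'_p$ to $v'_q$ with the same
label.

Arbitrary ends $p,q$ at $K$ are connected by fewer than $6n$ auxiliary
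edges. Since $K$ is a tree, the concatenation of the corresponding
paths in $G$ is homotopic to $\gamma_{pq}$ relative to the endpoints.
Thus there is a path $\gamma'_{pq}$ in $G'$ from $v'_p$ to $v'_q$, of
length at most $36n^2W$, whose label is homotopic relative to the
endpoints to the label of $\gamma_{pq}$. Furthermore, if $p,q$ are the
two ends of one long branch, then its segment from $v_p$ to $v_q$ is
traversed by $r$. Hence its label is also the label of a path from
$v'_p$ to $v'_q$.

The circuit $c$ is an alternating concatenation of such segments and
of fewer than $3n$ paths $\gamma_{pq}$. Replacing each piece by its
counterpart in $G'$, we obtain a closed path of length at most
$\sigma+3n\cdot 36n^2W$. Its label is homotopic to the label of $c$,
so it represents the same conjugacy class. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:well-defined}]
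We will use several times the inequality $8n<n^3$. Put
$U=\lfloor V/(6n)\rfloor$. If $U<|R|$, then $V<6n|R|$, and by
Lemma~\ref{lem:preimages} we have $d(G_V,R)\leq 60$ and
$d(G'_V,R)\leq 60$. Hence we can assume $U\geq |R|\geq 3$. Then
$V<6n(U+1)\leq 8nU$, so that
\begin{equation}
\label{eq:first}
d(G_V,G_U)\leq 60,\qquad d(G'_V,G'_U)\leq 60.
\end{equation}

Let $c$ be a shortest circuit of $G_U$ and let $\sigma$ be its length.
After possibly interchanging the two sequences, we can assume that
$G'_U$ has a circuit $c'$ of length at most $\sigma$. Put
$$W=\max\{|R|,\lfloor\sigma/(6n)\rfloor\}.$$
We have $W\leq U$ and $\sigma<6n(W+1)\leq 8nW$. We claim that
\begin{equation}
\label{eq:second}
d(G'_W,G'_U)\leq 70.
\end{equation}
If $U\leq 8nW$, this follows from Lemma~\ref{lem:preimages}.
Otherwise, the image of $c'$ in $G'_{8nW}$ is too short to cross every
edge. Since $c'$ also misses an edge of $G'_U$, Lemma~\ref{lem:shadow}
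gives $d(G'_{8nW},G'_U)\leq 10$. By Lemma~\ref{lem:preimages} we have
$d(G'_W,G'_{8nW})\leq 60$, which justifies the claim.

Apply Lemma~\ref{lem:return} to $G'_V$ and the common loop. We obtain
a loop $r$ that is carried by both $G'_V$ and $G_U$, and crosses some
edge of $G'_V$ at most twice. It is also carried by $G'_W$. Now one of
the conclusions of Lemma~\ref{lem:circuit} holds for $G=G_U$ and
$G'=G'_W$. Indeed, if $W>|R|$, then $\sigma\geq 6nW$ and the lemma
applies. If $W=|R|$, then $G'_W=R$ and conclusion (ii) is obvious.

In case (i), the class $r$ is simple, so Lemma~\ref{lem:crossings}
gives $d([r],G'_V)\leq 35$. Together with~(\ref{eq:first}) this yields
$d(G_V,G'_V)\leq 60+15+35$.

In case (ii), the loop representing $c$ in $G'_W$ has length less than
$(8n+108n^3)W<n^8W$. Hence it crosses some edge fewer than $n^8$
times. Since $c$ misses an edge of $G_U$, Lemmas~\ref{lem:shadow}
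and~\ref{lem:crossings} give
$$d(G_U,G'_W)\leq d(G_U,[c])+d([c],G'_W)\leq 5+175.$$
Together with~(\ref{eq:first}) and~(\ref{eq:second}) this yields
$d(G_V,G'_V)\leq 60+180+70+60=370$.
\end{proof}

We also need to know what happens if one of the two sequences
continues beyond the top of the other.

\begin{lemma}
\label{lem:top}
Let $G_V$ be a term of a folding sequence, carrying a loop $h$ that
represents an element of $A$. If $V\geq t(A)$, then
$d(G_V,A)\leq 430$.
\end{lemma}

\begin{proof}
Write $t=t(A)$. If $V<6nt$, then $d(G_V,G_t)\leq 60$ by
Lemma~\ref{lem:preimages}, and $d(G_t,G^A_t)\leq 370$ by
Proposition~\ref{prop:well-defined}. This suffices, since $A$ lies in
the shadow of $G^A_t$.

If $V\geq 6nt$, then Lemma~\ref{lem:return} provides a loop $r$
dominating $h$ at volume $t$ and crossing some edge of $G_V$ at most
twice. In $G^A_t$ the loop $h$ lies in the subgraph representing $A$,
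and hence so does $r$. Thus $r$ is simple and $d([r],A)\leq 1$. By
Lemma~\ref{lem:crossings} we get $d(G_V,A)\leq 36$.
\end{proof}

\section{Hyperbolicity}
\label{sec:hyperbolicity}

We now assemble the projection paths into slim triangles and deduce
Theorem~\ref{thm:main}. We use Bowditch's version of a criterion of
Masur--Schleimer \cite{MS}.

\begin{theorem}[{\cite[Proposition 3.1]{B}}]
\label{thm:criterion}
For every $M$ there are $\delta$ and $D_0$ with the following
property. Let $X$ be a connected graph. Suppose that for all vertices
$x,y$ we are given a connected subgraph $L(x,y)$ containing $x$ and
$y$, so that
\begin{enumerate}[(i)]
\item
if $x,y$ are equal or adjacent, then $L(x,y)$ has diameter at most $M$
in $X$,
\item
for all $x,y,z$, the subgraph $L(x,y)$ lies in the
$M$--neighbourhood of $L(x,z)\cup L(z,y)$.
\end{enumerate}
Then $X$ is $\delta$--hyperbolic, and $L(x,y)$ is at Hausdorff
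distance at most $D_0$ from any geodesic joining $x$ and $y$.
\end{theorem}

\begin{defin}
For vertices $A,B$ of $\FF$, let $(A|B)$ be the largest
$V\leq\min\{t(A),t(B)\}$ such that $G^A_V$ and $G^B_V$ carry a common
loop. It exists, since $V=|R|$ has this property. We put
$$P(A,B)=\bigcup_{V=(A|B)}^{t(A)}\pi_V(A)\ \cup
\bigcup_{V=(A|B)}^{t(B)}\pi_V(B).$$
Let $L(A,B)$ be the subgraph spanned by all the vertices at distance
at most $370$ from some vertex of $P(A,B)$.
\end{defin}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify the hypotheses of Theorem~\ref{thm:criterion} with
$M=1600$. First note that by Proposition~\ref{prop:well-defined} we
have
\begin{equation}
\label{eq:fellow}
d(\pi_V(A),\pi_V(B))\leq 370\quad\text{for all } |R|\leq V\leq (A|B).
\end{equation}
Consecutive projections of a vertex satisfy $d\leq 10$, by
Lemma~\ref{lem:preimages}. Hence $L(A,B)$ is connected. It contains
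$A$ and $B$.

For condition (i), let $A,B$ be equal or adjacent, with
$t(A)\leq t(B)$. Some loop represents an element of both $A$ and $B$,
and it is carried by all the terms of both sequences. Thus
$(A|B)=t(A)$. By Lemma~\ref{lem:top}, all the vertices of $P(A,B)$ are
within distance $430$ of $A$. Hence $L(A,B)$ has diameter at most
$2(430+370)=1600$.

For condition (ii), it suffices to show that $P(A,B)$ lies in the
$540$--neighbourhood of $P(A,C)\cup P(C,B)$. By symmetry, we only need
to consider $\pi_V(A)$ with $V\geq (A|B)$.

If $V\geq (A|C)$, then $\pi_V(A)\subset P(A,C)$. Otherwise,
(\ref{eq:fellow}) gives $d(\pi_V(A),\pi_V(C))\leq 370$. If now
$V\geq (C|B)$, then $\pi_V(C)\subset P(C,B)$ and we are done. We are
left with the case
$$(A|B)\leq V<V^*,\quad\text{where } V^*=\min\{(A|C),(C|B)\}.$$

The graph $G^C_{V^*}$ carries a loop $h$ carried by $G^A_{V^*}$, and a
loop $h'$ carried by $G^B_{V^*}$. Let $U\leq V^*$ be the index
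provided by Proposition~\ref{prop:domination} for $G^C_{V^*},h$ and
$h'$. We claim that $U\leq (A|B)$. This is clear if $U=|R|$.
Otherwise, there is a loop dominating both $h$ and $h'$ at volume $U$.
It is carried by both $G^A_U$ and $G^B_U$, which proves the claim.

Thus $U\leq V\leq V^*$, and Proposition~\ref{prop:domination}(i) gives
$d(\pi_V(C),\pi_{V^*}(C))\leq 170$. Consequently,
$$d(\pi_V(A),\pi_{V^*}(C))\leq 370+170=540.$$
By the definition of $V^*$, the set $\pi_{V^*}(C)$ is contained in
$P(A,C)$ or in $P(C,B)$. This proves condition (ii).

Since $M$ does not depend on $n$, neither does the constant $\delta$
given by Theorem~\ref{thm:criterion}.
\end{proof}

\section{Folding sequences and geodesics}
\label{sec:geodesics}

It remains to prove Theorem~\ref{thm:geodesics}. The constants of
Section~\ref{sec:hyperbolicity} depend neither on $R$ nor on the
choices in Definition~\ref{def:projection}. Hence it will be enough to
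compare an arbitrary folding sequence with an adapted one. For this we
use the following result, attributed to White.

\begin{prop}[{\cite[Proposition 3.15]{FM}}]
\label{prop:candidates}
Let $G,R$ be marked graphs. The supremum over non-trivial conjugacy
classes of the ratio of the length in $R$ to the length in $G$ is
attained on a loop of $G$ that is an embedded circle, a figure-eight
or a barbell. In particular, this loop crosses every edge of $G$ at
most twice, and some edge exactly once.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:geodesics}]
Let $G=G_t\to\ldots\to R$ be a folding sequence. By~(\ref{eq:taut}),
every path in $G$ with reduced label extends to a longer one. A
sufficiently long such path repeats an oriented edge, so $G$ carries
some loop. The ratio in Proposition~\ref{prop:candidates} is at most
$1$, with equality exactly for the carried loops. Hence $G$ carries a
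loop $g$ of length at most $2t$ crossing some edge exactly once. Such
a class is primitive, and so simple. Put $A=[g]$. By
Lemma~\ref{lem:crossings} we have $d(A,G)\leq 35$.

Let $B$ be the endpoint of the given geodesic in the shadow of $R$. In
Definition~\ref{def:projection}, choose for $B$ the sequence
consisting of $R$ alone. Then $(A|B)=|R|$, and $P(A,B)$ is the union
of all the projections of $A$. By Theorem~\ref{thm:criterion}, it is
at Hausdorff distance at most $D_0+371$ from any geodesic joining $A$
and $B$.

We now compare the sequences $(G_V)$ and $(G^A_V)$, all of whose terms
carry $g$. For $V\leq\min\{t,t(A)\}$ we have $d(G_V,G^A_V)\leq 370$,
by Proposition~\ref{prop:well-defined}. For $t(A)<V\leq t$ we have
$d(G_V,A)\leq 430$, by Lemma~\ref{lem:top}. For $t<V\leq t(A)$, the
loop $g$ has length less than $2V$, so it crosses some edge of $G^A_V$
at most once. Then Lemma~\ref{lem:crossings} gives
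$d(G^A_V,A)\leq 35$, and hence $d(G^A_V,G)\leq 70$.

Thus the union of the shadows of the graphs $G_V$ is at Hausdorff
distance at most $430$ from $P(A,B)$. Finally, the other endpoint of
the given geodesic is within distance $35$ of $A$. By
Theorem~\ref{thm:main}, the Hausdorff distance between this geodesic
and a geodesic from $A$ to $B$ is bounded in terms of $\delta$ alone.
The sum of these three bounds is the required constant $D$.
\end{proof}

\end{document}
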